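\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\w}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{defi}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\setlist[enumerate]{label={(\alph*)}}
\numberwithin{equation}{section}

\title{The Cauchy problem for knotted vortex filaments\\ in 3D Navier-Stokes}
\author{Claude}
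\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the 3D incompressible Navier-Stokes equations with initial vorticity concentrated on a knot or a link. For every link type and every choice of circulations, however large, we find an open set of curves whose solution is smooth for all positive times. No symmetry is assumed. We prove that the set of filaments with a global solution is open, and that it is stable under replacing a curve by a thin closed braid around it. In particular, global regularity for a helical filament extends to all nearby periodic curves. We also show that the knots we construct untie: the region of high vorticity passes from a knotted solid torus to an unknotted one. The main tool is a Liouville theorem for the equation linearized at the Lamb-Oseen vortex, which yields estimates independent of the distance between the strands.
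\end{abstract}

{\small\tableofcontents}

\section{Introduction}
The subject of this paper is the global regularity of vortex filaments with large circulation. We consider the Navier-Stokes equations with unit viscosity,
\begin{equation}\label{NS}
\pa_tu+u\cdot\na u-\Delta u+\na p=0,\qquad \na\cdot u=0,\qquad u|_{t=0}=u_0,
\end{equation}
on $\DD=\RR^3$ or $\DD=\RR^2\times\TT$, where $\TT=\RR/2\pi\ZZ$. The vorticity $\w=\curl u$ is initially carried by disjoint oriented closed curves $\Gamma_1,\dots,\Gamma_m$ in $\DD$:
\begin{equation}\label{data}
\w_0=\sum_{i=1}^m\alpha_i\delta_{\Gamma_i},\qquad
u_0(x)=\sum_{i=1}^m\frac{\alpha_i}{4\pi}\int_{\Gamma_i}\frac{dy\wedge(x-y)}{|x-y|^3}.
\end{equation}
In the periodic case the integrals run over the lifts of the curves to $\RR^3$. The numbers $\alpha_i$ are the circulations. These data have infinite energy and are critical for \eqref{NS}, so no rescaling makes them small.

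For small circulations, global existence is due to Giga and Miyakawa \cite{GM}; see also \cite{KT}. The relation with the binormal flow in that regime is studied in \cite{FV,FIV}. For arbitrary circulation, Bedrossian, Germain and Harrop-Griffiths \cite{BGH} constructed a local-in-time solution for every smooth closed curve, and global solutions for small perturbations of a straight filament. Uniqueness criteria for the straight filament are given in \cite{BG}.

The other global results for large circulation rely on a continuous symmetry. Parallel lines lead to the planar equations \cite{GMO,GW,GG}. A circle leads to axisymmetric flow without swirl, where existence was proved in \cite{FS}, uniqueness in \cite{GS1,LL}, and Kelvin's law of motion in \cite{GS2}. Gancedo and Hidalgo-Torn\'e \cite{GH} proved global well-posedness for a helix, where the swirl does not vanish; see \cite{MTL,Vila,GH2} for other helical data. As far as we know, coaxial circles are the only filaments in $\RR^3$ of finite length for which global regularity at large circulation has been established.

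Knotted vortices have been produced in the laboratory, and they are seen to untie \cite{KI}. Changes of vortex topology in global smooth solutions were obtained in \cite{ELP}, for smooth data built from Beltrami fields. We know of no such result for filaments of large circulation.

In this work we remove the symmetry assumption on an open set of curves that meets every link type. This does not follow from the classical stability theory of large solutions \cite{PRST}, for two reasons. First, two distinct filaments of circulation $\alpha$ are at distance at least $c|\alpha|$ even in the weakest critical norm $\sup_t\sqrt t\,\|e^{t\Delta}\cdot\|_\infty$, however close the curves are. Second, our knots consist of strands at a small distance $\rho$ from each other, and these interact in a fully nonlinear way at time $\rho^2$. The solution has to be controlled through this interaction, up to a time independent of $\rho$.

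\subsection{General notation}
Functions on $\RR^2\times\TT$ are regarded as periodic functions on $\RR^3$. We write $x=(\widetilde x,x_3)$, and $a\lesssim b$ if $a\le Cb$ with $C$ depending only on the fixed parameters. Constants never depend on $\rho$. The Lamb-Oseen vortex of unit circulation is
\[
O(x,t)=\frac{(-x_2,x_1,0)}{2\pi|\widetilde x|^2}\big(1-e^{-|\widetilde x|^2/4t}\big),\qquad
\curl O=Ge_3,\qquad G(\widetilde x,t)=\frac{e^{-|\widetilde x|^2/4t}}{4\pi t}.
\]
With $\PP$ the Leray projector, we set
\[
B(f,g)(t)=\int_0^te^{(t-s)\Delta}\PP\dive(f\otimes g)(s)\,ds,\qquad \LL_Uv=B(U,v)+B(v,U).
\]
The kernel of $e^{t\Delta}\PP\dive$ is bounded by $C(|x|+\sqrt t)^{-4}$, so this operator has norm $\lesssim t^{-1/2}$ on every $L^p$. For $0<\kappa<1/2$, let $X^\kappa_T$ be the Banach space of Borel fields on $\RR^3\times(0,T]$ with norm $\sup t^{1/2-\kappa}|v(x,t)|$. Then
\begin{equation}\label{bilinear}
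\norm{B(f,v)}_{X^\kappa_T}+\norm{B(v,f)}_{X^\kappa_T}\lesssim\sup\big(\sqrt t\,|f|\big)\norm v_{X^\kappa_T}.
\end{equation}
We use the rescalings and the cylinders
\[
f^{x_0,t}(y,s)=\sqrt t\,f(x_0+\sqrt t\,y,ts),\qquad Q_\Lambda=\{|y|\le\Lambda\}\times[\Lambda^{-1},1].
\]

The following facts on bounded mild solutions are standard; see \cite[Section 4]{KNSS}. They are unique and smooth, they depend continuously on their data in $L^\infty$, and they can be continued as long as they stay bounded. If $\sqrt s\,|u|\le C$ on $[t/2,t]$, then $\|\na^ku(t)\|_\infty\lesssim t^{-(k+1)/2}$.

\subsection{Statement of results and outline of the proof}
Fix $\theta\in(0,1]$. A \emph{link} $L$ is a finite family of disjoint, embedded, oriented closed curves of class $C^{1,\theta}$ in $\DD$, each with a real circulation. Two links are close if they have the same circulations and regular parametrizations that are close in $C^{1,\theta}$. We always write $U_0=e^{t\Delta}u_0$, with $u_0$ given by \eqref{data}.

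\begin{defi}\label{def:sol}
A filament solution on $(0,T)$ is a field $u$, bounded on compact subintervals, such that $u=U_0-B(u,u)$, and $u-U_0\in X^\kappa_{T'}$ for some $\kappa\in(0,1/2)$ and $T'>0$.
\end{defi}

The integral $B(u,u)$ converges absolutely by \eqref{early} below. A filament solution is smooth for $t>0$, and its vorticity tends to $\w_0$ in distributions as $t\to0$.

\begin{theo}[Local-in-time well-posedness]\label{theo:local}
Every link has a unique maximal filament solution.
\end{theo}

For smooth curves, local existence is known from \cite{BGH,GH}, in a different functional setting. Our proof does not use those constructions. We denote by $\GG$ the set of links whose solution is defined for all $t>0$. The main result is the following.

\begin{theo}[Global-in-time well-posedness in every link type]\label{theo:main}
Take any isotopy class of smooth oriented links in $\RR^3$, and assign an arbitrary circulation to each component. Then there is a nonempty open set of links in this class, with these circulations, each of which has a unique global smooth filament solution.
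\end{theo}

We deduce it from a description of $\GG$, which needs one more definition.

\begin{defi}\label{def:cable}
Let $\Gamma:\RR/\ell\ZZ\to\DD$ be a smooth component of a link, parametrized by arclength. Choose a smooth periodic positive orthonormal frame $(e_1,e_2,\Gamma')$, and put $E(z)\xi=\xi_1e_1(z)+\xi_2e_2(z)$. A \emph{pattern} consists of smooth maps $b_1,\dots,b_n:\RR\to\RR^2$, with distinct values at each $z$, and real numbers $\alpha_1,\dots,\alpha_n$ whose sum is the circulation of $\Gamma$. We require $b_j(z+\ell)=b_{\pi(j)}(z)$ and $\alpha_j=\alpha_{\pi(j)}$ for some permutation $\pi$. The strands
\[
\gamma_j(z)=\Gamma(z)+\rho E(z)b_j(z),\qquad 0\le z\le\ell,
\]
with circulations $\alpha_j$, form a closed braid around $\Gamma$. Given a pattern on each component of a smooth link $L$, the union of these braids is the \emph{cable} $L^\rho$.
\end{defi}

\begin{theo}\label{theo:structure}
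The following holds both in $\RR^3$ and in $\RR^2\times\TT$.
\begin{enumerate}
\item The set $\GG$ is open.
\item If $L\in\GG$ is smooth, then for any patterns $L^\rho\in\GG$ for all small $\rho$.
\item The set $\GG$ contains every circle in $\RR^3$, every helix $(R\cos z,R\sin z,z)$ in $\RR^2\times\TT$, and every link whose circulations all vanish.
\end{enumerate}
\end{theo}

Part (c) is included for use with (a) and (b); for circles and helices, global regularity is due to \cite{FS,GS1} and \cite{GH}. By (a), the helical symmetry in \cite{GH} can be broken. The $\alpha_j$ in (b) may have either sign. For example, a thin antiparallel pair of arbitrary circulation, running along a closed curve of arbitrary shape, has a global smooth solution.

Our last result describes what happens to the braid. Let
\[
\Omega_t=\big\{x:|\w(x,t)|\ge\tfrac12\norm{\w(t)}_\infty\big\}.
\]

\begin{theo}[Change of topology]\label{theo:untie}
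Let $L^\rho$ be the cables of a smooth link $L$. There are $T_0,C,\kappa,\beta>0$ such that, for all small $\rho$, the solution exists on $(0,T_0]$ and
\begin{equation}\label{merge}
\sqrt t\,\norm{u(t)-U_0(t)}_\infty\le t^\kappa+C\min\{t/\rho^2,\rho^2/t\}^\beta .
\end{equation}
Suppose also that $L$ is a single curve $\Gamma$ and that all strands have the same nonzero circulation. Then there is $M$ such that, for all small $\rho$, the set $\Omega_t$ is a closed tubular neighborhood of $L^\rho$ for $0<t\le\rho^2/M$, and of $\Gamma$ for $M\rho^2\le t\le1/M$.
\end{theo}

When $\Gamma$ is a circle, this gives for every knot type and every nonzero circulation a global smooth solution in which $\Omega_t$ passes from a solid torus of that knot type to an unknotted one.

\begin{remark}
The admissible thickness $\rho$ and the size of the open sets depend on the circulations, and the proof gives no explicit bound for them. We do not prove global regularity for every curve, nor uniqueness outside the class of Definition \ref{def:sol}.
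\end{remark}

In Section \ref{sec:approx} we construct an approximate solution. It is the heat flow, except for times near $\rho^2$, when in each normal plane it is a solution of the planar Navier-Stokes equations with $n$ vortices. Slowly varying planar solutions were used in \cite{CG} for smooth data. Since we work with the integral equation in $L^\infty$, the approximation need not be continuous or divergence free, and we never write the equations in curved coordinates.

The error is smaller than the critical size by a factor $t^\kappa$, where $\kappa>0$ is small. We therefore have to invert $I+\LL_U$ on $X^\kappa_T$, uniformly in $\rho$, although $\LL_U$ is large. This is done in Section \ref{sec:linear} by a blow-up argument in the spirit of \cite{Simon,KNSS}. A failure of the estimate produces a nonzero solution of the equation linearized at one Lamb-Oseen vortex. A further blow-up makes this solution independent of $x_3$, and then an identity of Gallay and Wayne \cite{GW} shows that it vanishes. The principle that small times are governed by the planar problem also underlies \cite{BGH,BG}.

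Theorem \ref{theo:untie} is proved in Section \ref{sec:topology}, and Theorems \ref{theo:main} and \ref{theo:structure} in Section \ref{sec:global}.

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{Geometrical setting}
Let $d$ be the distance to a closed set $\Sigma\subset\RR^3$. We call $\Sigma$ \emph{$A$-thin} if
\[
\big|\{y:|y-x|<R,\ d(y)<r\}\big|\le ARr^2\qquad\text{for all }x\text{ and }0<r\le R.
\]
A field $U$ is \emph{$A$-tubular} if $|U|\le A/(d+\sqrt t)$ for some $A$-thin set. This notion is invariant under rigid motions and under $U\mapsto U^{x_0,t}$. Summing over dyadic values of $d$ gives, for such a field,
\begin{equation}\label{localenergy}
\int_{|y-x|<R}|U(y,s)|^2dy\lesssim R\log(2+R/\sqrt s).
\end{equation}

\begin{lem}\label{lem:locality}
If $U,V$ are $A$-tubular on $(0,1]$ and $\Lambda\ge2$, then
\begin{gather}
\int_0^{1/\Lambda}\!\!\int(1+|y|)^{-4}|U|^2\,dy\,ds\lesssim\Lambda^{-1/2},\label{early}\\
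|B(U,U)-B(V,V)|(0,1)\lesssim\Lambda^{-1/2}+\sup_{Q_\Lambda}|U-V|.\label{locality}
\end{gather}
\end{lem}
\begin{proof}
Summing \eqref{localenergy} over dyadic $R$ gives \eqref{early}. It also gives
\[
\int_0^1\int_{|y|>\Lambda}|y|^{-4}|U|^2\,dy\,ds\lesssim\Lambda^{-2}.
\]
These two bounds control the integrals defining $B(U,U)$ and $B(V,V)$ outside $Q_\Lambda$. On $Q_\Lambda$ we use $|U\otimes U-V\otimes V|\le2As^{-1/2}|U-V|$.
\end{proof}

The field $U_0$ is the convolution of $\w_0$ with a kernel $k_t$ satisfying $|\na^jk_t|\lesssim(|x|+\sqrt t)^{-2-j}$. Hence, if
\begin{equation}\label{length}
|\w_0|(\{|y-x|<r\})\le Ar\qquad\text{for all }x,r,
\end{equation}
then $|U_0|\lesssim(\dist(x,\operatorname{supp}\w_0)+\sqrt t)^{-1}$.

The links in a small neighborhood of a given link satisfy \eqref{length} and are thin, with a uniform constant. The same holds for the cables $L^\rho$, because each strand is $C^1$-close to a component of $L$. To check thinness, cover the curves by balls of radius $r$ when $r\le1$, and use that they lie in a fixed vertical cylinder when $r\ge1$. In both situations $U_0$ is therefore uniformly tubular.

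\begin{lem}\label{lem:straighten}
Let $\w_0$ and $\w_0^*$ satisfy \eqref{length}, and let $\Lambda\ge2$. Suppose that, up to measures supported in $\{|y|\ge2\Lambda\}$, they are carried by arcs $\gamma_j$ and $\gamma_j^*$, $1\le j\le n$, with the same circulations. Suppose that the arcs are parametrized on $[-A\Lambda,A\Lambda]$ with speed at most $A$, and that $\|\gamma_j-\gamma_j^*\|_{C^1}\le A\Lambda^{-4}$. Then $|U_0-U_0^*|\lesssim\Lambda^{-1}$ on $Q_\Lambda$.
\end{lem}
\begin{proof}
The distant parts contribute $O(\Lambda^{-1})$. For $s\ge\Lambda^{-1}$ we have $|k_s|+|\na k_s|\lesssim\Lambda^{3/2}$, so the contributions of the arcs differ by $O(\Lambda\cdot\Lambda^{3/2}\cdot\Lambda^{-4})$.
\end{proof}

\subsection{Planar models}
Given circulations $\alpha_1,\dots,\alpha_n$, points $b=(b_1,\dots,b_n)$ of $\RR^2$ and a time $\tau>0$, put
\[
V_0^b(x,t)=\sum_j\alpha_jO(\widetilde x-b_j,t).
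\]
Let $V^{b,\tau}$ equal $V_0^b$ for $t\le\tau$, and let it be the planar Navier-Stokes solution starting from $V_0^b(\tau)$ for $t\ge\tau$. If $n=1$, then $V^{b,\tau}=V_0^b$. The next lemma is proved in Appendix \ref{app:planar}.

\begin{lem}\label{lem:planar}
Let $n\le A$ and $\sum|\alpha_j|\le A$. There are $N\ge1$ and $\beta\in(0,1/2)$, depending only on an upper bound for $\sum|\alpha_j|$, such that
\begin{gather}
|V^{b,\tau}(x,t)|\lesssim\big(\min_j|\widetilde x-b_j|+\sqrt t\big)^{-1},\label{pl1}\\
\|V^{b,\tau}(t)-V^{b',\tau}(t)\|_\infty+\|V_0^{b}(t)-V_0^{b'}(t)\|_\infty\lesssim|b-b'|\,\tau^{-1}(t/\tau)^N\quad(t\ge\tau).\label{pl2}
\end{gather}
If, for some $\rho\ge\sqrt\tau$,
\begin{equation}\label{separation}
\rho/A\le|b_i-b_j|\le A\rho\qquad\text{for }i\ne j,
\end{equation}
then $V=V^{b,\tau}$ and $V_0=V_0^b$ satisfy, for all $t>0$,
\begin{gather}
\sqrt t\,\norm{V-V_0}_\infty\lesssim\min\{t/\rho^2,\rho^2/t\}^\beta,\label{pl3}\\
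\sqrt t\,\norm{V-V_0+B(V,V)}_\infty\lesssim\sqrt\tau/\rho.\label{pl4}
\end{gather}
\end{lem}

A \emph{model} is the image under a rigid motion of a pair $(V^{b,\tau},V_0^b)$ satisfying all the hypotheses of Lemma \ref{lem:planar}. Its \emph{defect} is $\sqrt\tau/\rho$. Rescalings of models are models with the same defect. A single Lamb-Oseen vortex, including the zero field, is a model with arbitrarily small defect.

\begin{defi}\label{def:adm}
A Borel field $U$ on $\RR^3\times(0,1/A]$ is $(A,\mu)$-admissible for $u_0$ if it is $A$-tubular and has the following property. For every $x_0$ and $t\le1/A$, with $\Lambda=t^{-\mu}$, there is a model $(V,V_0)$ of defect at most $A/\Lambda$ such that
\begin{equation}\label{adm}
|U^{x_0,t}-V|+|U_0^{x_0,t}-V_0|\le A/\Lambda\qquad\text{on }Q_\Lambda.
\end{equation}
\end{defi}

We always take $0<\mu<1/4$ and $A^\mu\ge2$.

\begin{lem}\label{lem:residual}
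If $U$ is admissible, then $R=U-U_0+B(U,U)$ satisfies $\sqrt t\,|R|\lesssim t^{\mu/2}$.
\end{lem}
\begin{proof}
Rescale so that the point considered is $(0,1)$. By \eqref{adm}, \eqref{pl1} and \eqref{locality}, the value of $R$ there differs from that of $V-V_0+B(V,V)$ by $O(\Lambda^{-1/2})$. Now apply \eqref{pl4}.
\end{proof}

\subsection{Approximate solution}
\begin{prop}\label{prop:link}
Given a link, there are $A,\mu$ such that $U_0$ is $(A,\mu)$-admissible for every link in a neighborhood of it.
\end{prop}
\begin{proof}
Take $\mu=\theta/12$ and put $r=\Lambda\sqrt t$, which is small if $A$ is large. If $x_0$ is at distance more than $2r$ from the link, take $V=V_0=0$ and use the tubular bound.

Otherwise, let $p$ be a closest point of the link. If $C$ is large, the link meets the ball of radius $2r$ about $x_0$ only along the arc of parameter length $Cr$ on each side of $p$. After rescaling, the $C^1$ distance between this arc and its tangent line at $p$ is $O(\Lambda r^\theta)=O(\Lambda^{-4})$. Lemma \ref{lem:straighten} gives \eqref{adm}, with $V=V_0$ the Lamb-Oseen vortex along that line.
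\end{proof}

\begin{prop}\label{prop:cable}
Given a smooth link $L$ and patterns, there are $A,\mu$ and $a\in(0,1)$ such that, for all small $\rho$, the cable $L^\rho$ has an $(A,\mu)$-admissible field $U=U_0+W$. The correction $W$ vanishes unless $\rho^{2+a}<t\le\rho^{2-a}$ and $\dist(x,L)<1$. It satisfies
\begin{equation}\label{Wbound}
\sqrt t\,|W|\lesssim\min\{t/\rho^2,\rho^2/t\}^\beta.
\end{equation}
\end{prop}
\begin{proof}
Let $N,\beta$ be given by Lemma \ref{lem:planar} for the circulations in the patterns, and set
\[
a=\frac1{4N+8},\qquad\mu=\frac{a\beta}{16},\qquad t_1=\rho^{2+a},\qquad t_2=\rho^{2-a}.
\]
The construction is local, so we work near one component $\Gamma$. In a fixed thin tube around $\Gamma$, write $x=\Gamma(z)+E(z)\xi$. Define
\[
W(x,t)=E(z)\big(V^{\rho b(z),t_1}-V_0^{\rho b(z)}\big)(\xi,t)\qquad\text{in the tube, for }t_1<t\le t_2,
\]
and $W=0$ elsewhere. This is well defined, because the weighted configuration $b(z)$ is $\ell$-periodic up to relabeling. Estimate \eqref{Wbound} follows from \eqref{pl3}. By \eqref{pl1}, $U$ is uniformly tubular.

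It remains to check \eqref{adm}. Put $r=\Lambda\sqrt t=t^{1/2-\mu}$. If $x_0$ is at distance more than $2r$ from the cable, take the zero model. Otherwise the ball of radius $2r$ about $x_0$ lies in the tube. If $z_0$ is the coordinate of $x_0$, then $|z-z_0|\lesssim r$ and $|\xi|\lesssim r+\rho$ on this ball. There are three cases.

\emph{Case $t\le t_1$.} Here $W=0$ up to time $t$, and $r\le\rho^{1+a/4}$. The strands have bounded curvature and are at distance $\gtrsim\rho$ from each other. Only one of them meets the ball, so the proof of Proposition \ref{prop:link} applies.

\emph{Case $t_1<t\le t_2$.} Here $\rho\le t^{1/3}$ and $r\le\rho^{1-a}$. For $|z-z_0|\lesssim r$, compare the strands with the parallel lines $\gamma_j(z_0)+(z-z_0)\Gamma'(z_0)$. The rescaled $C^1$ distance is
\[
O\big(\Lambda(r+\rho)\big)=O(\Lambda^2t^{1/3})=O(\Lambda^{-4}).
\]
We take as model the rescaling of $(V^{\rho b(z_0),t_1},V_0^{\rho b(z_0)})$, placed in the frame at $\Gamma(z_0)$. Its defect is $\rho^{a/2}\le t^{a/6}\le\Lambda^{-1}$. Lemma \ref{lem:straighten} bounds $U_0^{x_0,t}-V_0$.

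We still have to compare $W$ with $V-V_0$. Both vanish before time $t_1$. On the ball we have $|E(z)-E(z_0)|\lesssim r$ and $\rho|b(z)-b(z_0)|\lesssim\rho r$. Moreover, $\xi$ differs from the flat coordinate $E(z_0)^T(x-\Gamma(z_0))$ by $O(r(r+\rho))$. A shift of $\xi$ amounts to a shift of the points $b_j$. Hence \eqref{pl1} and \eqref{pl2} give, on $Q_\Lambda$,
\[
|W^{x_0,t}-(V-V_0)|\lesssim\sqrt{t_2}\,\Big(\frac r{\sqrt{t_1}}+\frac{r(r+\rho)}{t_1}\Big(\frac{t_2}{t_1}\Big)^N\Big)
\lesssim\rho^{1-a(2N+4)}=\rho^{1/2}\le\Lambda^{-1}.
\]

\emph{Case $t>t_2$.} Here $\rho\le t^{1/2+a/4}$. Compare every strand with the tangent line of $\Gamma$ at $z_0$. The rescaled $C^1$ distance is
\[
O\big(\rho/\sqrt t+\Lambda(r+\rho)\big)=O(\Lambda^{-4}).
\]
Take $V=V_0$ to be the Lamb-Oseen vortex along this line, with circulation $\sum\alpha_j$. Lemma \ref{lem:straighten} bounds $U_0^{x_0,t}-V_0$. By \eqref{Wbound},
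\[
|W^{x_0,t}|\lesssim\Lambda^{1/2}(\Lambda\rho^2/t)^\beta\le\Lambda\,t^{a\beta/2}\le\Lambda^{-1}\qquad\text{on }Q_\Lambda.\qedhere
\]
\end{proof}

\section{Linear estimates, short time existence}\label{sec:linear}
In the first two subsections, $\kappa\in(0,1/2)$ is arbitrary and fixed.

\subsection{A Liouville theorem}
\begin{lem}\label{lem:compact}
Suppose that $\sqrt t\,|U_k|\le C$ on $\RR^3\times(0,1]$, and that $U_k\to U$ weakly-$*$ on $\RR^3\times(\delta,1)$ for every $\delta>0$. Suppose that
\[
\norm{v_k}_{X^\kappa_1}\le1,\qquad|v_k(0,1)|\ge\tfrac12,\qquad\norm{v_k+\LL_{U_k}v_k}_{X^\kappa_1}\to0.
\]
Then a subsequence of $v_k$ converges locally uniformly to a nonzero $v\in X_1^\kappa$ with $v+\LL_Uv=0$.
\end{lem}
\begin{proof}
We have $|U_k\otimes v_k|\le Cs^{\kappa-1}$, which is integrable at $s=0$. Hence the fields $\LL_{U_k}v_k$ are uniformly H\"older continuous on $\RR^3\times[\delta,1]$. A subsequence of them converges locally uniformly, and so does the corresponding subsequence of $v_k$. The products $U_k\otimes v_k$ then converge weakly-$*$, and the same bound lets us pass to the limit in the integral. Finally, $|v(0,1)|\ge1/2$.
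\end{proof}

\begin{prop}\label{prop:liouville}
Let $U=\sum_j\alpha_jO(\widetilde x-b_j,t)+Z$ be a finite sum of parallel Lamb-Oseen vortices plus a field $Z\in X_1^\beta$, where $\beta\in(0,1/2)$. If $v\in X^\kappa_1$ and $v+\LL_Uv=0$, then $v=0$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to one vortex.} We may assume that the $b_j$ are distinct. Suppose that $v\ne0$. Then $m_k=\norm v_{X^\kappa_{1/k}}>0$ for every $k$, since a solution that vanishes on an initial interval vanishes identically, by Gronwall's lemma. Choose $t_k\le1/k$ and $x_k$ with $t_k^{1/2-\kappa}|v(x_k,t_k)|\ge m_k/2$, and put
\begin{equation}\label{blowup}
v_k=m_k^{-1}t_k^{-\kappa}\,v^{x_k,t_k}.
\end{equation}
These fields solve the equation with coefficient $U^{x_k,t_k}$. The rescalings of $Z$ tend to zero, and along a subsequence at most one vortex stays at bounded distance from the origin. By Lemma \ref{lem:compact} and a translation, we obtain a nonzero solution for $U=\alpha O$, with some $\alpha\in\RR$.

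\emph{Step 2: reduction to two dimensions.} The field $\alpha O$ does not depend on $x_3$. The convolution of $v$ in $x_3$ with a Schwartz function is therefore again a solution. Choose this function with compactly supported Fourier transform and such that the convolution is nonzero, and call the result $v$. Bernstein's inequality gives $\norm{\pa_3v(t)}_\infty\le C\norm{v(t)}_\infty$.

Now repeat the blow-up \eqref{blowup}. We have $|\pa_3v_k|\le C\sqrt{t_k}\,s^{\kappa-1/2}$, so the limit is independent of $x_3$. The limiting coefficient is a translate of $\alpha O$, since the zero field admits no nonzero solution. It is thus enough to show that a solution $v=(v_h,v_3)$ independent of $x_3$ vanishes. From now on all norms are taken in $\RR^2$.

\emph{Step 3: spatial decay.} The field $v$ is divergence free and smooth for $t>0$. Parabolic regularity on $[t/2,t]$ gives $|\na v|\lesssim t^{\kappa-1}$. With $w=\curl v_h$,
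\begin{equation}\label{planarlinear}
\pa_tv_3+U\cdot\na v_3=\Delta v_3,\qquad\pa_tw+U\cdot\na w=\Delta w-\alpha v_h\cdot\na G.
\end{equation}
For fixed $t$, the integral equation shows that $e^{(t-s)\Delta}v(s)\to0$ in $C^1$ as $s\to0$. Hence both $g=v_3$ and $g=w$ satisfy $|g|\lesssim t^{\kappa-1}$ and
\[
g(t)=-\int_0^te^{(t-s)\Delta}\dive(Ug+f)\,ds,\qquad|f|\lesssim s^{\kappa-1/2}G.
\]
Here $f=0$ for $v_3$ and $f=\alpha v_hG$ for $w$.

For $q>2$ we have $\norm{U(s)}_q\lesssim s^{1/q-1/2}$. Suppose that $\norm{g(s)}_p\lesssim s^{\kappa-1+1/p}$, and let $1/p_1=1/p+1/q\le1$. Then
\[
\norm{Ug+f}_{p_1}\lesssim s^{\kappa-3/2+1/p_1}.
\]
If $1/p_1>1/2-\kappa$, this is integrable at $s=0$, and we get $\norm{g(t)}_{p_1}\lesssim t^{\kappa-1+1/p_1}$. Starting from $p=\infty$, take $q$ slightly larger than $2$ in the first two steps. A third step reaches $p_1=1$. Thus
\[
\norm{v_3(t)}_1+\norm{w(t)}_1\lesssim t^\kappa.
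\]

\emph{Step 4: conclusion.} Let $S(t,s)$ be the solution operator of $\pa_t+U\cdot\na-\Delta$. It is positive and a contraction on $L^1$, so $v_3=0$. For the same reason,
\[
w(t)=-\alpha\int_0^tS(t,s)(v_h\cdot\na G)(s)\,ds.
\]
Since $U\cdot\na G=0$, we have $S(t,s)G(s)=G(t)$. By Cauchy-Schwarz, $(S(t,s)g)^2\le G(t)\,S(t,s)(g^2/G(s))$. Hence $S(t,s)$ is a contraction from $L^2(G(s)^{-1})$ to $L^2(G(t)^{-1})$. The norm of $v_h\cdot\na G$ in $L^2(G(s)^{-1})$ is $O(s^{\kappa-1})$, and so
\[
\mathcal N(t):=\int\frac{w^2}G\,d\widetilde x\lesssim t^{2\kappa}.
\]

By the integral equation and dominated convergence, $v_h$ tends to zero at spatial infinity. Therefore $v_h=K*w$, where $K(y)=y^\perp/(2\pi|y|^2)$. The weighted energy inequality for \eqref{planarlinear} reads
\[
\mathcal N'(t)\le-2\alpha\int\frac{w\,v_h\cdot\na G}G=\frac\alpha t\iint y\cdot K(y-y')\,w(y)w(y')\,dy\,dy'.
\]
The last integral vanishes on exchanging $y$ and $y'$, because $(y-y')\cdot K(y-y')=0$. This is the cancellation found in \cite{GW}. Since $\mathcal N(0^+)=0$, we conclude that $w=0$ and $v=0$.
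\end{proof}

\subsection{The uniform estimate}
\begin{prop}\label{prop:linear}
There are $T_0,C>0$, depending only on $A,\mu,\kappa$, with the following property. For every $(A,\mu)$-admissible $U$ and every $T\le T_0$, the operator $I+\LL_U$ is invertible on $X_T^\kappa$, and its inverse has norm at most $C$.
\end{prop}
\begin{proof}
By \eqref{bilinear} and the method of continuity, it suffices to prove
\[
\norm v_{X^\kappa_T}\le C\norm{v+\lambda\LL_Uv}_{X^\kappa_T}\qquad\text{for all }\lambda\in[0,1].
\]
If this fails, there are $T_k\to0$, admissible fields $U_k$, numbers $\lambda_k\in[0,1]$, and $v_k$ of norm one in $X^\kappa_{T_k}$, such that the norm of $v_k+\lambda_k\LL_{U_k}v_k$ tends to zero. Choose $(x_k,t_k)$ with $t_k^{1/2-\kappa}|v_k(x_k,t_k)|\ge1/2$. We shall apply Lemma \ref{lem:compact} to $t_k^{-\kappa}v_k^{x_k,t_k}$ and $\lambda_kU_k^{x_k,t_k}$.

Since $t_k\to0$, \eqref{adm} provides models $(V_k,V_{0,k})$ such that $U_k^{x_k,t_k}-V_k\to0$ locally uniformly. Let $\rho_k$ be their parameters in \eqref{separation}. Pass to a subsequence along which $\lambda_k$, the circulations and the directions of the axes converge, and each axis either converges or leaves every compact set. Then $V_{0,k}$ converges to a finite sum of parallel Lamb-Oseen vortices.

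We may also assume that $\rho_k$ converges in $[0,\infty]$, and that $V_k-V_{0,k}$ converges weakly-$*$ to a field $Z$. By \eqref{pl3}, $Z=0$ if $\rho_k$ tends to $0$ or $\infty$, and $Z\in X_1^\beta$ otherwise. After a rotation, the limit of $\lambda_kU_k^{x_k,t_k}$ therefore has the form required in Proposition \ref{prop:liouville}. This contradicts Lemma \ref{lem:compact}.
\end{proof}

\subsection{Short time existence}
\begin{theo}\label{theo:fixedpoint}
Given $A,\mu$, put $\kappa=\mu/4$. There is $T_0>0$ such that, for every $U$ which is $(A,\mu)$-admissible for $u_0$, the equation $u=U_0-B(u,u)$ has a solution on $(0,T_0]$ with
\begin{equation}\label{close}
|u-U|\le t^{\kappa-1/2}.
\end{equation}
\end{theo}
\begin{proof}
With $u=U+v$, the equation becomes
\[
v=-(I+\LL_U)^{-1}\big(R+B(v,v)\big).
\]
Lemma \ref{lem:residual} gives $\norm R_{X^\kappa_T}\lesssim T^\kappa$. By \eqref{bilinear}, $\norm{B(v,v')}_{X_T^\kappa}\lesssim T^\kappa\norm v_{X_T^\kappa}\norm{v'}_{X_T^\kappa}$. By Proposition \ref{prop:linear}, the right-hand side is a contraction of the unit ball of $X^\kappa_T$ when $T$ is small.
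\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:local}]
Existence follows from Proposition \ref{prop:link} and Theorem \ref{theo:fixedpoint}. Let $u_1,u_2$ be two filament solutions. Then $y_i=u_i-U_0$ belongs to $X^\kappa_T$ for some common $\kappa$ and $T$. The difference $v=u_1-u_2$ satisfies
\[
v+\LL_{U_0}v=-B(y_1,v)-B(v,y_2).
\]
Proposition \ref{prop:linear} and \eqref{bilinear} give $\norm v_{X_T^\kappa}\le CT^\kappa\norm v_{X_T^\kappa}$ for small $T$. So $v$ vanishes near $t=0$, and then for all times by uniqueness of bounded mild solutions.
\end{proof}

By uniqueness, a filament solution inherits every Euclidean symmetry of $u_0$, including periodicity.

\section{Change of topology}\label{sec:topology}
\begin{proof}[Proof of Theorem \ref{theo:untie}]
Apply Theorem \ref{theo:fixedpoint} to the field of Proposition \ref{prop:cable}. Since $W=0$ near $t=0$, the result is the filament solution of $L^\rho$. It exists up to a time $T_0$ independent of $\rho$, and \eqref{merge} follows from \eqref{close} and \eqref{Wbound}.

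For the second statement, let $\alpha$ be the circulation of each strand. If $t\le\rho^2/M$, put $\Sigma=L^\rho$ and $\alpha'=\alpha$. If $M\rho^2\le t\le1/M$, put $\Sigma=\Gamma$ and $\alpha'=n\alpha$. Below, $o(1)$ denotes a quantity that tends to zero as $M\to\infty$, uniformly in small $\rho$ and in these times.

By \eqref{merge}, $\sqrt t\,\norm{u-U_0}_\infty=o(1)$. Both $u$ and $U_0$ have third derivatives bounded by $Ct^{-2}$. Interpolation gives
\[
t\norm{\w-e^{t\Delta}\w_0}_\infty+t^{3/2}\norm{\na(\w-e^{t\Delta}\w_0)}_\infty=o(1).
\]
On the scale $\sqrt t$, the measure $\w_0$ is locally asymptotic to a straight line of circulation $\alpha'$ tangent to $\Sigma$. In the first range this holds because $\sqrt t\ll\rho$, and in the second because $\rho\ll\sqrt t\ll1$. Let $d=\dist(\cdot,\Sigma)$. By the Gaussian decay of the heat kernel,
\[
\frac{4\pi t}{|\alpha'|}\,|\w|=e^{-d^2/4t}+o(1)\qquad\text{uniformly in }x.
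\]
On the set where $1/4\le e^{-d^2/4t}\le3/4$, the same expansion holds after applying $\sqrt t\,\na$.

For large $M$, the boundary of $\Omega_t$ therefore lies in this set, and $|\w|$ has negative derivative there along each normal ray of $\Sigma$. Each such ray crosses the boundary exactly once, and transversally. Hence $\Omega_t$ is a bundle of normal discs over $\Sigma$.
\end{proof}

\section{Global in time existence}\label{sec:global}
Throughout this section $L$ is a link, with maximal solution $u$ on $(0,T(L))$. We let $L_k$ be either a sequence of links converging to $L$, or a sequence of cables $L^{\rho_k}$ with $\rho_k\to0$. The corresponding solutions are denoted by $u_k$. By Propositions \ref{prop:link} and \ref{prop:cable}, for large $k$ they satisfy \eqref{close} on a common interval $(0,T_0]$, with uniformly admissible fields $U_k$. We may assume that $T_0<T(L)$.

\begin{prop}\label{prop:continuity}
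For each $t\in(0,T(L))$, the solution $u_k$ exists up to time $t$ when $k$ is large, and $u_k(t)\to u(t)$ uniformly.
\end{prop}
\begin{proof}
For fixed $t>0$ and large $k$, we have $U_k(t)=U_{0,k}(t)$. Also $U_{0,k}(t)\to U_0(t)$ uniformly, since the curves or strands converge in $C^1$.

Take any sequence $x_k\in\DD$. After extraction, it either converges or tends to infinity. Since $\sqrt t\,|u_k|\lesssim1$, a further subsequence of $u_k(\cdot+x_k)$ converges locally uniformly on $\RR^3\times(0,T_0]$. By \eqref{early} and \eqref{close}, the times $s<\delta$ contribute uniformly little to $B(u_k,u_k)$ as $\delta\to0$. We can therefore pass to the limit in the integral equation and in \eqref{close}.

The limit is a filament solution. Its datum is a translate of $u_0$ if $x_k$ converges, and zero if $x_k$ tends to infinity. The same reasoning applies to $u(\cdot+x_k)$, and by Theorem \ref{theo:local} the two limits agree. As $x_k$ was arbitrary, $u_k(t)\to u(t)$ uniformly for each $t\le T_0$. For later times we use the continuous dependence of bounded mild solutions.
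\end{proof}

In $\RR^2\times\TT$, let $F$ be the total flux of vorticity through a horizontal plane. It is the same for $L$ and for $L_k$ when $k$ is large. In $\RR^3$ we put $F=0$.

\begin{lem}\label{lem:energy}
After decreasing $T_0$, the norms $\norm{u_k(T_0)-FO(\cdot,1)}_{L^2(\DD)}$ are bounded for large $k$.
\end{lem}
\begin{proof}
We drop the index $k$. Let $\chi$ be the indicator function of the complement of a large compact set containing the unit neighborhood of all the links. On the support of $\chi$ we have $|U_0|\lesssim1$ and $|u|\lesssim t^{\kappa-1/2}$. The field $y=u-U_0$ solves
\[
y+B(\chi U_0,y)+B(y,\chi u)=-\int_0^te^{(t-s)\Delta}\PP\dive H\,ds,
\]
where $H=(1-\chi)u\otimes u+\chi U_0\otimes U_0$. By \eqref{close} and the tubular bounds, $\norm{H(s)}_2\lesssim s^{\kappa-1}$.

For $p=2$ and $p=\infty$, consider the norm $\sup_{t\le T_0}\sqrt t\,\norm{y(t)}_p$. In both norms the operator $y\mapsto B(\chi U_0,y)+B(y,\chi u)$ has size $O(T_0^\kappa)$. We know that $y$ has finite norm for $p=\infty$, so it is given by the Neumann series. The right-hand side has bounded norm for $p=2$, and hence $\norm{y(T_0)}_2\lesssim1$.

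It remains to consider $U_0(T_0)-FO(\cdot,1)$, which is uniformly bounded. In $\RR^3$ it is $O(|x|^{-2})$. In $\RR^2\times\TT$, the vertical average of $u_0$ is the planar Biot-Savart field of a compactly supported measure of total mass $Fe_3$. The remainder decays exponentially in $|\widetilde x|$. So the difference is $O(|\widetilde x|^{-2})$. In both cases it is bounded in $L^2(\DD)$.
\end{proof}

A bounded mild solution that differs from a Lamb-Oseen vortex by an $L^2$ field keeps this property, and the difference lies in every $H^k$ at later times. The energy estimates below are therefore justified. Such a solution can be continued as long as $\norm\w_2$ stays bounded. The next lemma is proved in Appendix \ref{app:large}.

\begin{lem}\label{lem:eventual}
Given $E$ and $F$, there is $\tau$ with the following property. Every bounded mild solution on $\DD\times[0,\tau]$ with $\norm{u(0)-FO(\cdot,1)}_2\le E$ extends to a global smooth solution.
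\end{lem}

\begin{proof}[Proof of Theorem \ref{theo:structure}]
Let $L\in\GG$. Take the bound $E$ from Lemma \ref{lem:energy}, and then $\tau$ from Lemma \ref{lem:eventual}. By Proposition \ref{prop:continuity}, $u_k$ exists up to time $T_0+\tau$ for large $k$. It is therefore global. This proves (a) and (b).

We turn to (c). If all circulations vanish, then $u=0$. For a circle, $u_0$ is invariant under rotations about the axis and under reflections in planes containing it. So $u$ is axisymmetric without swirl. By Lemma \ref{lem:energy} for the constant sequence, $u$ lies in $H^2$ after time $T_0$. Axisymmetric data in $H^2$ without swirl have global smooth solutions \cite{UY,LMNP}.

For a helix, $u$ is helical, and we argue as in \cite{MTL,GH}. The norms $\norm{\w(\cdot,x_3)}_{L^p(\RR^2)}$ do not depend on $x_3$. The planar Ladyzhenskaya inequality therefore gives $\norm\w_4^2\lesssim\norm\w_2\norm{\na\w}_2$, and the vorticity equation yields
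\[
\frac d{dt}\norm\w_2^2\lesssim\norm\w_2^4.
\]
The energy estimate for $u-FO(\cdot,t)$ shows that $\norm\w_2^2$ is integrable on bounded intervals after $T_0$. By Gronwall's lemma, $\norm\w_2$ cannot blow up.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Alexander's theorem \cite{Al}, every oriented link is isotopic to a closed braid. It is therefore isotopic to the cables of a circle for some pattern. Give each strand the circulation of the component it belongs to, and give the circle the sum over all strands. By parts (c) and (b) of Theorem \ref{theo:structure}, a sufficiently thin cable belongs to $\GG$. By part (a), so do all nearby links, and these are in the same isotopy class.
\end{proof}

\appendix
\section{Appendix}
\subsection{Analysis of planar vortices}\label{app:planar}
We use Osada's theorem \cite{Os}, in the form given in \cite{GMO}. Let $V=K*\zeta$ be a smooth bounded planar field with $\sup_t\norm{\zeta(t)}_1\le m$. Then the fundamental solution $P$ of $\pa_t+V\cdot\na-\Delta$ satisfies
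\begin{equation}\label{osada}
\begin{gathered}
0\le P(x,t;y,s)\le\frac C{t-s}\,e^{-|x-y|^2/C(t-s)},\\
|P(x,t;y,s)-P(x,t;y',s)|\le\frac{C|y-y'|^\gamma}{(t-s)^{1+\gamma/2}},
\end{gathered}
\end{equation}
where $C$ and $\gamma\in(0,1)$ depend only on $m$.

\begin{proof}[Proof of Lemma \ref{lem:planar}]
Here $x\in\RR^2$. Put $G_j=G(x-b_j,t)$. For $t\ge\tau$, the vorticity of $V=V^{b,\tau}$ is $\sum\alpha_jp_j$, where
\[
\pa_tp_j+V\cdot\na p_j=\Delta p_j,\qquad p_j(\tau)=G_j(\tau).
\]
Each $p_j$ is a probability density, so \eqref{osada} holds with $m=\sum|\alpha_j|$. It gives
\begin{equation}\label{gauss}
p_j\lesssim t^{-1}e^{-|x-b_j|^2/Ct},\qquad|K*p_j|\lesssim(|x-b_j|+\sqrt t)^{-1},
\end{equation}
with constants depending only on $m$. This proves \eqref{pl1}.

The function $\delta(t)=\|V^{b,\tau}(t)-V^{b',\tau}(t)\|_\infty$ satisfies
\[
\delta(t)\le C\frac{|b-b'|}\tau+C_m\int_\tau^t(t-s)^{-1/2}s^{-1/2}\delta(s)\,ds.
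\]
Choose $N$ with $C_m\int_0^1(1-s)^{-1/2}s^{N-1/2}ds\le1/2$. Multiplying by $(\tau/t)^N$ and taking suprema gives \eqref{pl2} for $V$. The bound for $V_0$ follows from $|\na O|\lesssim1/t$.

Assume now \eqref{separation}, and rescale so that $\rho=1$. Following \cite{GW}, consider the relative entropy $H_j=\int p_j\log(p_j/G_j)$. We have
\[
H_j'=-\int p_j\Big|\na\log\frac{p_j}{G_j}\Big|^2+\frac{J_j}{2t},\qquad J_j=\int(x-b_j)\cdot V\,p_j\,dx.
\]
By the Gaussian logarithmic Sobolev inequality, the first integral is at least $H_j/t$. Thus $(tH_j)'\le|J_j|/2$, with $H_j(\tau)=0$.

By antisymmetry, $\int(x-b_j)\cdot(K*p_j)\,p_j=0$. For $t\le2$, we may thus replace $V$ by $\sum_{i\ne j}\alpha_iK*p_i$ in $J_j$. Then \eqref{gauss} and \eqref{separation} give $|J_j|\lesssim\sqrt t$.

For $t\ge2$, we replace $V$ instead by $\sum_i\alpha_iK*(p_i-p_j)$. By \eqref{osada}, $\norm{p_i-p_j}_\infty\lesssim t^{-1-\gamma/2}$. Using
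\begin{equation}\label{BS}
\norm{K*f}_\infty\lesssim\norm f_1^{1/2}\norm f_\infty^{1/2},
\end{equation}
we obtain $|J_j|\lesssim t^{-\gamma/4}$. Hence $H_j\lesssim\min\{t^{1/2},t^{-\gamma/4}\}$. Pinsker's inequality $\norm{p_j-G_j}_1^2\le2H_j$ and \eqref{BS} now give \eqref{pl3}, with $\beta=\gamma/16$.

Finally, write $O_j=O(\cdot-b_j)$. The field $\dive(O_j\otimes O_j)$ is a gradient, so
\[
V-V_0+B(V,V)=\sum_{i\ne j}\alpha_i\alpha_j\int_0^{\min\{t,\tau\}}e^{(t-s)\Delta}\PP\dive(O_i\otimes O_j)\,ds.
\]
For $i\ne j$ we have $|O_i||O_j|\lesssim s^{-1/2}$, by \eqref{separation}. The right-hand side is therefore $O(\sqrt{\tau/t})$, which is \eqref{pl4}.
\end{proof}

\subsection{Analysis for large times}\label{app:large}
\begin{proof}[Proof of Lemma \ref{lem:eventual}]
In $\RR^3$ we have $F=0$. The energy identity gives a time $t_*\le\tau$ at which $\norm u_2^2\norm{\na u}_2^2\le E^4/\tau$. If $\tau$ is large, Leray's small data theorem applies from that time.

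In $\RR^2\times\TT$ we combine the logarithmic energy estimate of \cite{GMa} with the splitting used for thin domains \cite{RS}. Let $\tau\ge2$ and $w=u-FO(\cdot,t+\tau)$. We have $\norm{w(0)}_2^2\lesssim\log\tau$ and $|\na O(\cdot,t+\tau)|\lesssim1/\tau$. The energy estimate gives
\[
\sup_{[0,\tau]}\norm w_2^2+\int_0^\tau\norm{\na w}_2^2\,dt\lesssim\log\tau.
\]
Let a bar denote the average in $x_3$, put $u'=u-\bar u$, and define
\[
Z=\norm\w_2^2,\qquad D=\norm{\na\w}_2^2,\qquad a=\norm{\bar u_3}_2^2,\qquad b=\norm{\bar\w_3}_2^2,\qquad c=\norm{\na\bar u_3}_2^2.
\]
There is $t_*\le\tau$ with $Z(t_*)\lesssim\tau^{-1}\log\tau$ and $a(t_*)\lesssim\log\tau$. Note that $b+c\le Z$, and that $\norm{u'}_{H^2}^2\lesssim D$ by Poincar\'e's inequality.

Expand the stretching term $\int\w\cdot\na u\cdot\w$ into averages and oscillations. Terms with exactly one oscillating factor vanish. Those with two or three are $O(Z^{1/2}\norm{\na u'}_4^2)=O(Z^{1/2}D)$. Since the horizontal part $\bar\w_h$ is orthogonal to $\na\bar u_3$, the remaining term is
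\[
\int\bar\w_h\cdot\na\bar u_h\cdot\bar\w_h\lesssim b^{1/2}\norm{\bar\w_h}_4^2\lesssim(bcD)^{1/2}.
\]
The functions $\bar u_3$ and $\bar\w_3$ solve planar advection-diffusion equations. Their forcing terms are derivatives of the averages of $u'\otimes u'$ and of $u'\cdot\na u'$, respectively. We conclude that
\[
\dot Z+D\le C_1bc+CZ^{1/2}D,\qquad\dot a+2c\le CZ^{1/2}D,\qquad\dot b\le CZ^{1/2}D.
\]
Hence $Y=Z+C_1ab$ satisfies
\[
\dot Y+D\le C(1+a+b)Z^{1/2}D,\qquad Y(t_*)\lesssim\tau^{-1}\log^2\tau.
\]

Let $\tau$ be large. As long as $Y\le\tau^{-1/2}$ and $a\le a(t_*)+1$, we have $\dot Y\le-D/2$. This gives $Y\le Y(t_*)$ and $\int_{t_*}^tD\le2Y(t_*)$, and therefore $a\le a(t_*)+1/2$. By continuity, both conditions hold for as long as the solution exists. So $Z$ stays bounded and the solution is global.
\end{proof}

\end{document}
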